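\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\MC}{\mathcal{M}_C}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{A Coulomb branch that is not stably rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Coulomb branches of 3d $\mathcal{N}=4$ gauge theories whose matter representation need not be of cotangent type. It has been expected that every such space is birational to the classical Coulomb branch $T^*T^\vee/W$, and hence rational. We disprove this by giving an explicit representation of $\SL_2^3$ whose Coulomb branch is unirational but not stably rational. We also prove that Coulomb branches are rational when the gauge group has rank at most two, so our example has the smallest possible dimension.
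\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Three-dimensional gauge theory has supplied representation theory with a large class of Poisson varieties, known as Coulomb branches. Such a variety depends on a connected complex reductive group $G$ and a symplectic representation $M$ of $G$. In the physical picture of Seiberg and Witten~\cite{SW96}, it arises by quantum corrections from a classical space that depends only on $G$. Following a proposal of Nakajima~\cite{N16}, Braverman, Finkelberg, and Nakajima~\cite{BFN18} constructed it when $M$ is of cotangent type, meaning that $M=N\oplus N^*$ for a representation $N$. Braverman, Dhillon, Finkelberg, Raskin, and Travkin~\cite{BDFRT22} later removed this restriction.

One of the basic expectations in the subject is that the quantum corrections do not change the birational type of the classical space. For representations of cotangent type this is a theorem. In this paper we show that it is false in general. The quantum corrections can turn a rational variety into one that is not even stably rational.

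\subsection{Coulomb branches of noncotangent type}

A symplectic representation $M$ of $G$ is called \emph{anomaly free} if the induced map $\pi_4(G)\to\pi_4(\Sp(M))=\Z/2$ is zero. Put $\cO=\C[[z]]$ and let $\Gr_G$ be the affine Grassmannian. To an anomaly free representation, \cite{BDFRT22} attaches a commutative ring object $\cA_{G,M}$ in the $G_{\cO}$-equivariant derived category of $\Gr_G$. The \emph{Coulomb branch} is the affine variety
\[
\MC(G,M)=\Spec H^\bullet_{G_{\cO}}(\Gr_G,\cA_{G,M}).
\]
Let $T\subset G$ be a maximal torus with Lie algebra $\ft$, dual torus $T^\vee$, and Weyl group $W$. The Coulomb branch has dimension $2\dim T$ and comes with a morphism to $\ft/W$.

A different construction for noncotangent representations was given by Teleman~\cite{T22}. Quantizations have been studied by Shen, Su, and Xiong~\cite{SSX26} for a class of representations that includes orthosymplectic quivers, and a physical treatment appears in~\cite{DR25}. We use the definition of~\cite{BDFRT22} throughout.

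\subsection{The classical Coulomb branch}
\label{sec:classical}

The classical Coulomb branch is the quotient
\[
T^*T^\vee/W=(\ft\times T^\vee)/W.
\]
By the no-name lemma, it is birational to $\ft\times(T^\vee/W)$. The second factor is rational by a theorem of Farkas on multiplicative invariants of reflection groups~\cite{F86}. Thus the classical Coulomb branch is always rational.

The expectation that $\MC(G,M)$ is birational to $T^*T^\vee/W$ for a general symplectic representation is formulated in Section~1.8 of~\cite{BF18}. It is closely tied to the abelianization procedure of Bullimore, Dimofte, and Gaiotto~\cite{BDG17}. For $M$ of cotangent type, it was proved in Section~5 of~\cite{BFN18}. That proof uses the $G$-invariant Lagrangian subspace $N\subset M$. In its absence, descent along $\ft\to\ft/W$ involves a twisted action of the Weyl group, which plays a central role in~\cite{T22}. Such a twist can obstruct a birational isomorphism over $\ft/W$, but this does not decide the birational type of the total space. To our knowledge, no irrational Coulomb branch with connected gauge group was previously known.

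\subsection{Statement of the main result}

Recall that a variety $X$ is \emph{stably rational} if $X\times\mathbb{A}^n$ is rational for some $n$. It is \emph{retract rational} if the identity map of some dense open subset factors through an open subset of an affine space. Retract rationality is a stable birational invariant, and we have the implications
\[
\text{rational}\Longrightarrow\text{stably rational}\Longrightarrow\text{retract rational}\Longrightarrow\text{unirational}.
\]

Write $V_{ijk}=S^i\C^2\boxtimes S^j\C^2\boxtimes S^k\C^2$ for the irreducible representations of $\SL_2^3$. This representation is symplectic when $i+j+k$ is odd. We consider the $64$-dimensional symplectic representation
\begin{equation}
\label{eqn:M0}
M_0=V_{100}\oplus V_{122}\oplus V_{320}\oplus V_{302}\oplus V_{010}\oplus V_{012}\oplus V_{032}.
\end{equation}

\begin{theorem}
\label{thm:main}
The representation $M_0$ is anomaly free. Its Coulomb branch $\MC(\SL_2^3,M_0)$ is unirational but not retract rational, and therefore not stably rational. In particular, it is not stably birational to $T^*T^\vee/W$, nor to any Coulomb branch of cotangent type.
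\end{theorem}

We also determine the ranks in which this can happen.

\begin{theorem}
\label{thm:rank}
If $G$ is a connected reductive group of rank at most two, then $\MC(G,M)$ is rational for every anomaly free representation $M$. For every $m\geq3$, the group $\SL_2^m$ has an anomaly free representation whose Coulomb branch is not stably rational.
\end{theorem}

The proof has three steps. First we show that for $G=\SL_2^m$ the generic fiber of $\MC(G,M)\to\ft/W$ is a product of $m$ explicit conics. Next we use the homogeneity of their equations to trade two conics for a quadric surface. For $M_0$, this makes the Coulomb branch stably birational to a quadric surface bundle over $\PP^2$ with integer coefficients. Finally we reduce modulo $3$. The weights of $M_0$ are chosen so that the reduction is birational to the bundle of Hassett, Pirutka, and Tschinkel~\cite{HPT18}, which carries a nonzero unramified Brauer class. We conclude by the specialization method of Voisin~\cite{V15} and Colliot-Th\'el\`ene and Pirutka~\cite{CTP16}, in the form due to Schreieder~\cite{S19}.

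\section{Abelianization of Coulomb branches}

In this section, we describe the Coulomb branch over the generic point of $\ft$, keeping track of the Weyl group action.

\subsection{The ring object}

Let $\Lambda$ be the cocharacter lattice of $T$. We regard characters of $T$ as linear functions on $\ft$. Sums and products over the weights of a representation are always taken with multiplicity.

The object $\cA_{G,M}$ is initially twisted by half of the determinant line bundle of $M$. When $M$ is anomaly free, this line bundle has a multiplicative square root, which is used to remove the twist. We write
\[
R=H^\bullet_{G_{\cO}}(\Gr_G,\cA_{G,M}).
\]
This is an algebra over $H^\bullet_G(\mathrm{pt})=\C[\ft]^W$. We need the following facts from Sections~1 and~4 of~\cite{BDFRT22}.

\begin{enumerate}
\item[(F1)] The algebra $R$ is a finitely generated commutative domain.
\item[(F2)] The ring object $\cA_{G,M}$ is the $!$-pullback of $\cA_{\Sp(M),M}$. In particular, for the embedding $\iota:\Gr_T\to\Gr_G$ we have $\iota^!\cA_{G,M}=\cA_{T,M}$.
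\item[(F3)] If $M=N\oplus N^*$ and we use the square root determined by $N$, then $\cA_{G,M}$ is the ring object of~\cite{BFN19}, and $R$ is the Coulomb branch algebra of~\cite{BFN18}.
\end{enumerate}

For a torus, the algebra in (F3) is computed in Theorem~4.1 of~\cite{BFN18}. The summand supported at the point $z^\lambda\in\Gr_T$ is a free $\C[\ft]$-module of rank one. It has a generator $r^\lambda$, and these generators satisfy
\begin{equation}
\label{eqn:abelian}
r^\lambda r^\mu\doteq\prod_{\chi(\lambda)>0>\chi(\mu)}\chi^{\min(\chi(\lambda),-\chi(\mu))}\;r^{\lambda+\mu}.
\end{equation}
Here $\chi$ runs over the weights of $M=N\oplus N^*$, and $\doteq$ denotes equality up to a factor in $\C^*$.

\subsection{The Weyl group action}

For general $G$, we set
\[
\widetilde{R}=R\otimes_{\C[\ft]^W}\C(\ft).
\]
The group $W$ acts on this algebra through the second factor. The invariant subalgebra $\widetilde{R}^W$ is the coordinate ring of the generic fiber of $\MC(G,M)\to\ft/W$. The first part of the next proposition is the localization argument of Section~5 of~\cite{BFN18}; compare Section~4 of~\cite{BDFRT22}.

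\begin{proposition}
\label{prop:abelianization}
The algebra $\widetilde{R}$ has a $\C(\ft)$-basis $(r^\lambda)_{\lambda\in\Lambda}$ with the following properties.
\begin{enumerate}
\item[(a)] The elements $r^\lambda$ satisfy~\eqref{eqn:abelian}.
\item[(b)] We have $w(r^\lambda)\doteq r^{w\lambda}$ for all $w\in W$.
\item[(c)] If $w\lambda=\lambda$, then $w(r^\lambda)=r^\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\cA=\cA_{G,M}$. The restriction of $M$ to $T$ is of cotangent type, say $N\oplus N^*$. By (F2) and (F3), we have
\[
H_T^\bullet(\Gr_T,\iota^!\cA)=\bigoplus_{\lambda\in\Lambda}H_T^\bullet(i_\lambda^!\cA)=\bigoplus_{\lambda\in\Lambda}\C[\ft]\,r^\lambda,
\]
where $i_\lambda$ is the inclusion of $z^\lambda$. The square root restricted from $\Gr_G$ may differ from the one determined by $N$. Since $T$ is connected, the two are equivariantly isomorphic at each point $z^\lambda$, by an isomorphism that is unique up to sign. This affects the multiplication only by constants, so~\eqref{eqn:abelian} holds.

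Since $G$ is connected, the Leray--Hirsch theorem gives
\[
H_T^\bullet(\Gr_G,\cA)=R\otimes_{\C[\ft]^W}\C[\ft],
\]
and the normalizer of $T$ acts through the action of $W$ on $\C[\ft]$. Adjunction gives a map
\[
\iota_*:H_T^\bullet(\Gr_T,\iota^!\cA)\longrightarrow H_T^\bullet(\Gr_G,\cA).
\]
On each side, the product of two classes is obtained by taking their twisted external product on the convolution variety and applying the multiplication of the ring object. The convolution variety of $T$ embeds in that of $G$, and the multiplication of $\iota^!\cA$ is induced from that of $\cA$ by this embedding. Hence $\iota_*$ is an algebra homomorphism. The points $z^\lambda$ are exactly the $T$-fixed points of $\Gr_G$, so the localization theorem shows that $\iota_*$ becomes an isomorphism over $\C(\ft)$. This proves (a).

A representative of $w$ in the normalizer of $T$ carries $z^\lambda$ to $z^{w\lambda}$. It therefore maps $\C[\ft]r^\lambda$ semilinearly onto $\C[\ft]r^{w\lambda}$. A generator of the latter module is unique up to $\C^*$, and (b) follows.

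For (c), let $L\subset G$ be the centralizer of $\lambda$. It is a connected reductive group fixing $z^\lambda$, and its Weyl group $W_L$ is the stabilizer of $\lambda$ in $W$. The Leray--Hirsch theorem for $L$ gives
\[
\C[\ft]\,r^\lambda=H_L^\bullet(i_\lambda^!\cA)\otimes_{\C[\ft]^{W_L}}\C[\ft].
\]
The element $r^\lambda$ has the lowest possible degree in this graded module. It therefore lies in $H_L^\bullet(i_\lambda^!\cA)\otimes1$ and is fixed by $W_L$.
\end{proof}

If $\lambda_1,\dots,\lambda_m$ is a basis of $\Lambda$, then (a) shows that $\widetilde{R}$ is the Laurent polynomial ring over $\C(\ft)$ in the elements $r^{\lambda_e}$. Its fraction field is purely transcendental over $\C$. Consequently every Coulomb branch is unirational.

\section{Calculation of function fields}

In this section, we carry out the Weyl group descent for products of copies of $\SL_2$ and a few related groups. We then apply the result to groups of small rank and to the representation $M_0$.

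\subsection{Products of conics}
\label{sec:conics}

Suppose that $\Lambda$ has a basis $\lambda_1,\dots,\lambda_m$ such that $W$ contains, for each $e$, the reflection $s_e$ that negates $\lambda_e$ and fixes the other basis vectors. Let $W_0\cong(\Z/2)^m$ be the group generated by these reflections. For $G=\SL_2^m$, we take the basis of simple coroots, and then $W_0=W$.

Let $a_1,\dots,a_m$ be the dual coordinates on $\ft$, so that a weight has the form $\chi=\sum_e\chi_ea_e$ with $\chi_e\in\Z$. We set
\[
x_e=a_e^2,\qquad K=\C(\ft)^{W_0}=\C(x_1,\dots,x_m),\qquad F_e=\prod_{\chi_e>0}\chi^{\chi_e},
\]
where the product is over the weights of $M$.

\begin{proposition}
\label{prop:conics}
Each $F_e$ is a homogeneous polynomial in $x_1,\dots,x_m$, and there is an isomorphism of $K$-algebras
\[
\widetilde{R}^{W_0}\cong K[u_1,v_1,\dots,u_m,v_m]\big/\big(u_e^2-x_ev_e^2-F_e:1\leq e\leq m\big).
\]
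\end{proposition}

\begin{proof}
Put $y_e=r^{\lambda_e}$ and $y_e'=s_e(y_e)$. Parts (a) and (b) of Proposition~\ref{prop:abelianization} give $y_ey_e'\doteq F_e$. After multiplying $y_e$ by a constant, we may assume that $y_ey_e'=F_e$. By part (c), the reflections $s_f$ with $f\neq e$ fix both $y_e$ and $y_e'$. It follows that $F_e$ is $W_0$-invariant, as are the elements
\[
u_e=\frac{y_e+y_e'}{2},\qquad v_e=\frac{y_e-y_e'}{2a_e}.
\]
They satisfy $u_e^2-x_ev_e^2=F_e$. We obtain a homomorphism from the right hand side of the asserted isomorphism to the left hand side. After extending scalars from $K$ to $\C(\ft)$, both sides become the Laurent polynomial ring in the elements $y_e=u_e+a_ev_e$. Hence the homomorphism is an isomorphism.
\end{proof}

The $e$th conic is unchanged up to isomorphism if we multiply $F_e$ by the norm of a nonzero element $c\in K(a_e)$, since this amounts to replacing $y_e$ by $cy_e$. In particular, we may multiply $F_e$ by a square in $K^*$, by a nonzero constant, or by $x_e$, which is the norm of $\sqrt{-1}\,a_e$. We can thus make $F_e$ homogeneous of even degree in the variables $x_f$, and then homogeneous of degree zero. The following lemma applies to the resulting equations.

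\begin{lemma}
\label{lem:eliminate}
Let $k$ be a field of characteristic zero, let $\xi_1,\xi_2,g_1,g_2\in k^*$, and let $t$ be an indeterminate. The function field of the product of the two conics
\[
u_e^2-t\xi_ev_e^2=g_e\qquad(e=1,2)
\]
over $k(t)$ is isomorphic over $k$ to the function field of the quadric cone
\[
\xi_2(p_1^2-g_1q_1^2)=\xi_1(p_2^2-g_2q_2^2)
\]
in $\mathbb{A}^4_k$. The isomorphism is given by $p_e=u_e/v_e$ and $q_e=1/v_e$.
\end{lemma}

\begin{proof}
In the new variables, the equations read $t=(p_e^2-g_eq_e^2)/\xi_e$ for $e=1,2$. We use one of them to eliminate $t$.
\end{proof}

\subsection{Groups of rank at most two}

We first show that the twisting produces no irrational varieties in small rank.

\begin{proposition}
\label{prop:ranktwo}
If $G$ has rank at most two, then $\MC(G,M)$ is rational.
\end{proposition}

\begin{proof}
If $M$ is of cotangent type, this follows from the results recalled in Section~\ref{sec:classical}. Otherwise $M$ has a symplectic irreducible constituent. The connected center of $G$ acts trivially on such a constituent, while the central element $(2\rho^\vee)(-1)$ acts by $-1$, where $2\rho^\vee$ is the sum of the positive coroots. In rank at most two, this leaves the groups
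\[
\SL_2,\qquad\SL_2\times\C^*,\qquad\SL_2\times\SL_2,\qquad\SL_2\times\PGL_2,\qquad\Sp_4.
\]

For $\SL_2$, the polynomial $F_1$ is a constant times a power of $x_1$. Hence the conic has a rational point, and the Coulomb branch is rational. For $\SL_2\times\C^*$, the proof of Proposition~\ref{prop:conics}, applied with the single reflection $s_1$, identifies the generic fiber with the product of $\mathbb{G}_m$ and the conic $u_1^2-x_1v_1^2=F_1$ over $\C(x_1,a_2)$. The weights $ia_1+ja_2$ and $ia_1-ja_2$ have the same multiplicity in $M$. Thus $F_1$ is a product of a constant, a power of $x_1$, and factors $j^2a_2^2-i^2x_1$. All of these are norms, so the conic again has a rational point.

The remaining three groups satisfy the hypothesis of Section~\ref{sec:conics} with $m=2$. Set $t=x_1+x_2$, $\xi_e=x_e/t$, and $k=\C(\xi_1)$. After multiplying $y_e$ by $\sqrt{-1}\,a_e$ if necessary, and then by a power of $t$, we may replace $F_e$ by an element $g_e\in k^*$. By Lemma~\ref{lem:eliminate}, the fraction field of $\widetilde{R}^{W_0}$ is the function field of the cone over a smooth quadric surface over $k$. This quadric has a $k$-point by Tsen's theorem, so the field is purely transcendental over $\C$. This settles the two cases in which $W=W_0$.

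For $\Sp_4$, the group $W$ is generated by $W_0$ and the involution $\sigma$ exchanging $\lambda_1$ and $\lambda_2$. We may take $y_2=\sigma(y_1)$, and the modifications above preserve this relation. Then $\sigma$ exchanges $(p_1,q_1)$ with $(p_2,q_2)$ and acts nontrivially on $k$. By Galois descent, the field of $\sigma$-invariants is the function field of the cone over a smooth quadric surface over $k^\sigma=\C(\xi_1\xi_2)$. Tsen's theorem applies once more.
\end{proof}

\subsection{The representation $M_0$}

We now take $G=\SL_2^3$ and $M=M_0$. Define
\[
H(x_1,x_2,x_3)=x_1^2+x_2^2+x_3^2-2x_1x_2-2x_1x_3-2x_2x_3.
\]
This is the product of the four linear forms $a_1\pm a_2\pm a_3$. We also set
\[
f_1=(9x_1-4x_2)(9x_1-4x_3)\,H(x_1,4x_2,4x_3),\qquad f_2=9x_2-4x_3,\qquad f_3=1.
\]

\begin{lemma}
\label{lem:weights}
The representation $M_0$ is anomaly free. For $e=1,2,3$, the quotient $F_e/f_e$ is a power of $x_e$ times a square in $K^*$.
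\end{lemma}

\begin{proof}
For a symplectic group, $\pi_4$ is generated by the composite of a generator of $\pi_3$ with the suspended Hopf map. The map on $\pi_4$ induced by the $e$th factor of $G$ is therefore multiplication by the Dynkin index $\sum_{\chi_e>0}\chi_e^2$. This has the same parity as $d_e=\sum_{\chi_e>0}\chi_e$. Adding the contributions of the summands of~\eqref{eqn:M0} in order, we find
\begin{align*}
d_1&=1+9+12+12+0+0+0=34,\\
d_2&=0+12+8+0+1+3+12=36,\\
d_3&=0+12+0+8+0+4+8=32.
\end{align*}
These numbers are even, so $M_0$ is anomaly free.

Call a weight \emph{mixed} if at least two of its coordinates are nonzero. For a mixed dominant weight $\chi$, let $P_\chi$ be the product of a set of representatives of $W\chi/\{\pm1\}$. It is well defined up to sign and belongs to $K$. Grouping the factors of $F_e$ into orbits gives
\begin{equation}
\label{eqn:orbits}
F_e\doteq a_e^{n_e}\prod_{\chi}P_\chi^{\chi_e},
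\end{equation}
where $\chi$ runs over the mixed dominant weights of $M_0$. The integer $n_e$ is even because $F_e\in K$.

The mixed dominant weights of the summands of $M_0$ are as follows.
\[
\begin{array}{c|l}
V_{122}&(1,2,2),\ (1,2,0),\ (1,0,2)\\
V_{320}&(3,2,0),\ (1,2,0)\\
V_{302}&(3,0,2),\ (1,0,2)\\
V_{012}&(0,1,2)\\
V_{032}&(0,3,2),\ (0,1,2)
\end{array}
\]
Those of odd total multiplicity are $(1,2,2)$, $(3,2,0)$, $(3,0,2)$, and $(0,3,2)$. Up to sign, the corresponding polynomials $P_\chi$ are
\[
H(x_1,4x_2,4x_3),\qquad9x_1-4x_2,\qquad9x_1-4x_3,\qquad9x_2-4x_3.
\]
In the first three weights only $\chi_1$ is odd, and in the last only $\chi_2$ is odd. The lemma now follows from~\eqref{eqn:orbits}.
\end{proof}

Let $\mathcal{X}\subset\PP^2_{\Z}\times\PP^3_{\Z}$ be the hypersurface
\begin{equation}
\label{eqn:X}
x_1^4\,z_0^2+x_1^3x_2\,z_1^2+x_1^3f_2\,z_2^2+f_1\,z_3^2=0,
\end{equation}
where $(x_1:x_2:x_3)$ and $(z_0:z_1:z_2:z_3)$ are homogeneous coordinates. We write $X=\mathcal{X}_{\C}$. The four coefficients in~\eqref{eqn:X} are nonzero and have no common factor, so $X$ is an integral projective fourfold.

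\begin{proposition}
\label{prop:birational}
The Coulomb branch $\MC(\SL_2^3,M_0)$ is birational to $X\times\mathbb{A}^2$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:conics} and Lemma~\ref{lem:weights}, the generic fiber over $\ft/W$ is the product of the conics
\[
u_1^2-x_1v_1^2=f_1,\qquad u_2^2-x_2v_2^2=x_2f_2,\qquad u_3^2-x_3v_3^2=1.
\]
The third conic is rational over $K$ and contributes a factor $\mathbb{A}^1$. Write $(x_1,x_2,x_3)=(t,tx,ty)$ and $\bar{f}_e=f_e(1,x,y)$. Then $f_1=t^4\bar{f}_1$ and $x_2f_2=t^2x\bar{f}_2$. We remove the even powers of $t$ and apply Lemma~\ref{lem:eliminate} with
\[
k=\C(x,y),\qquad\xi_1=1,\qquad\xi_2=x,\qquad g_1=\bar{f}_1,\qquad g_2=x\bar{f}_2.
\]
Since $-1$ is a square, the resulting cone is defined by the diagonal form $\langle x,x\bar{f}_1,1,x\bar{f}_2\rangle$. Multiplying by $x$ shows that this form is similar to $\langle1,x,\bar{f}_2,\bar{f}_1\rangle$, which defines the generic fiber of $X\to\PP^2$. The cone is birational to the product of this quadric with $\mathbb{A}^1$, and the proposition follows.
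\end{proof}

\section{Irrationality of a quadric surface bundle}

In this section, we prove that $X$ is not retract rational by studying its reduction modulo $3$.

\subsection{The specialization method}

Let $Y$ be a proper variety over an algebraically closed field $k$ of characteristic different from two. A class in $H^2(k(Y),\Z/2)$ is \emph{unramified} if its residue vanishes at every divisorial valuation of $k(Y)$ over $k$. On a smooth variety, an unramified class extends to every local ring, and so it can be restricted to the function field of any subvariety. An \emph{alteration} of $Y$ is a proper, surjective, generically finite morphism from a smooth variety. By a theorem of Gabber, there is always an alteration of odd degree (see Section~2.2 of~\cite{S19}).

\begin{proposition}[\cite{S19}, Proposition~3.1]
\label{prop:specialization}
Let $S$ be a discrete valuation ring with residue field $k$, together with an embedding $S\subset\C$. Let $\mathcal{Z}$ be a flat proper $S$-scheme such that $Z=\mathcal{Z}_{\C}$ and $Y=\mathcal{Z}_k$ are integral. Let $\tau:Y'\to Y$ be an alteration of odd degree. Suppose that there is a nonzero unramified class $\alpha\in H^2(k(Y),\Z/2)$ such that
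\[
(\tau^*\alpha)|_E=0\in H^2(k(E),\Z/2)
\]
for every subvariety $E\subset\tau^{-1}(Y^{\mathrm{sing}})$. Then $Z$ is not retract rational.
\end{proposition}

We also use two classical facts about a quaternion class $(b,c)\in H^2(F,\Z/2)$ over a field $F\supset k$; see Theorems~2.2 and~2.3 of~\cite{S19}. The class is zero if and only if the form $\langle1,b,c,bc\rangle$ is isotropic. If it is nonzero, then it vanishes over the function field of a smooth quadric surface if and only if the form defining that surface is similar to $\langle1,b,c,bc\rangle$.

\subsection{Reduction modulo three}

From now on, $k=\overline{\mathbb{F}}_3$ and $Y=\mathcal{X}_k$. Modulo $3$ we have
\[
f_1\equiv x_2x_3H(x_1,x_2,x_3),\qquad f_2\equiv-x_3.
\]
Hence $Y$ is given by
\[
x_1^4\,z_0^2+x_1^3x_2\,z_1^2-x_1^3x_3\,z_2^2+x_2x_3H(x_1,x_2,x_3)\,z_3^2=0.
\]
The coefficients are still nonzero and without common factor, so $Y$ is integral. Put $x=x_2/x_1$, $y=x_3/x_1$, and $h=H(1,x,y)$. The generic fiber of $Y\to\PP^2_k$ is the smooth quadric surface defined by
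\[
q=\langle1,x,y,xyh\rangle.
\]
Up to similarity, this is the form in Example~8 of~\cite{HPT18}. We let
\[
\alpha=(x,y)\in H^2(k(Y),\Z/2).
\]
The properties of this class that we need are known from~\cite{HPT18} and the work of Schreieder~\cite{S19}; see also the exposition~\cite{CT19}. We include the short argument in order to check it for our model in characteristic three.

\begin{lemma}
\label{lem:local}
Let $L$ be a finite extension of $k(Y)$, and let $w$ be a discrete valuation of $L$ that is trivial on $k$. Suppose that the center $P$ of $w$ on $\PP^2_k$ is not the generic point. Then $\alpha$ vanishes over the completion $L_w$.
\end{lemma}

\begin{proof}
Let $D\subset\PP^2_k$ be the union of the three coordinate lines. There are three cases.

Suppose first that $P\notin D$. Then $x$ and $y$ are units at $w$. The residue field $\kappa(P)$ has transcendence degree at most one over $k$, so $(x(P),y(P))=0$ by Tsen's theorem. Thus $\langle1,x,y,xy\rangle$ is isotropic over the residue field of $w$. By Hensel's lemma, it is isotropic over $L_w$, and $\alpha$ vanishes.

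Suppose next that $P\in D$ and $H(P)\neq0$. On each coordinate line, $H$ restricts to the square of the difference of the other two coordinates. If $x_i(P)\neq0$, then $H/x_i^2$ is a unit at $w$ whose residue is a square. Hence $h$ is a square in $L_w$, and $q\cong\langle1,x,y,xy\rangle$ over this field. The form $q$ is isotropic over $k(Y)\subset L_w$, so $\alpha$ vanishes again.

Suppose finally that $P\in D$ and $H(P)=0$. Then $P$ is one of the points $(1:1:0)$, $(1:0:1)$, $(0:1:1)$. Accordingly, one of the functions $x$, $y$, $x/y$ is a unit with residue $1$, and is therefore a square in $L_w$. Since $(x,x)=(x,-1)=0$, each possibility gives $(x,y)=0$.
\end{proof}

\begin{proposition}
\label{prop:irrational}
The complex variety $X$ is not retract rational.
\end{proposition}

\begin{proof}
Let $S$ be the ring of Witt vectors of $k$, and choose an embedding of rings $S\subset\C$. The scheme $\mathcal{X}_S$ is projective over $S$. It is flat because~\eqref{eqn:X} is nonzero modulo $3$, and we have seen that $X$ and $Y$ are integral. We verify the remaining hypotheses of Proposition~\ref{prop:specialization} for the class $\alpha$.

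The class $(x,y)$ is nonzero over $k(x,y)$, since its residue along $x=0$ is the nonsquare $y$. The quadratic form $H$ has determinant $-4\neq0$ in $k$, so $h$ is irreducible. Therefore $q$ has nonsquare discriminant and is not similar to $\langle1,x,y,xy\rangle$. It follows that $\alpha\neq0$.

Let $w$ be a divisorial valuation of $k(Y)$. If its center on $\PP^2_k$ is the generic point, then $x$ and $y$ are units and $\alpha$ has zero residue. Otherwise the residue is zero by Lemma~\ref{lem:local}. Thus $\alpha$ is unramified.

Now let $\tau:Y'\to Y$ be an alteration of odd degree, and let $E\subset\tau^{-1}(Y^{\mathrm{sing}})$ be a subvariety. The generic fiber of $Y\to\PP^2_k$ is smooth, so $E$ does not dominate $\PP^2_k$. Blow up $Y'$ at the generic point of $E$, and let $w$ be the valuation of $L=k(Y')$ defined by the exceptional divisor. Its residue field $\kappa(w)$ is purely transcendental over $k(E)$.

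The class $\tau^*\alpha$ extends to the local ring of $Y'$ at $E$, and we pull this extension back to the valuation ring $\widehat{\cO}_w$ of $L_w$. The map
\[
H^2(\widehat{\cO}_w,\Z/2)\longrightarrow H^2(L_w,\Z/2)
\]
is injective, so the pullback is zero by Lemma~\ref{lem:local}. Restricting to the closed point, we find that $(\tau^*\alpha)|_E$ vanishes over $\kappa(w)$. A purely transcendental extension induces an injection on Galois cohomology, and hence $(\tau^*\alpha)|_E=0$. Proposition~\ref{prop:specialization} now applies.
\end{proof}

\section{Proof of the main result}

In this section, we assemble the preceding results and record some further examples.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The representation $M_0$ is anomaly free by Lemma~\ref{lem:weights}. Its Coulomb branch is unirational by the remark after Proposition~\ref{prop:abelianization}. By Proposition~\ref{prop:birational}, it is stably birational to $X$, which is not retract rational by Proposition~\ref{prop:irrational}. The last assertion holds because $T^*T^\vee/W$ and all Coulomb branches of cotangent type are rational, as recalled in Section~\ref{sec:classical}.
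\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The first assertion is Proposition~\ref{prop:ranktwo}. For $m\geq3$, let $\SL_2^m$ act on $M_0$ through its first three factors. Then $F_1$, $F_2$, $F_3$ are unchanged and $F_e=1$ for $e>3$. Propositions~\ref{prop:conics} and~\ref{prop:birational} show that the Coulomb branch is birational to $X\times\mathbb{A}^{2m-4}$. It is therefore not stably rational.
\end{proof}

For any representation $N$ of $\SL_2^m$, every weight of $N\oplus N^*$ has even multiplicity. Grouping weights as in~\eqref{eqn:orbits}, we see that adding $N\oplus N^*$ multiplies each $F_e$ by a square and a power of $x_e$. Thus $\MC(\SL_2^m,M_0\oplus N\oplus N^*)$ is not stably rational for any $N$ and any $m\geq3$. In particular, irrationality persists no matter how much matter of cotangent type is added.

Our examples use representations of higher spin, which allow us to choose the reduction modulo $3$. We do not know whether an irrational Coulomb branch can occur for a simple gauge group, or for an orthosymplectic quiver.

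\end{document}
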